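\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remarks}{Remarks}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\md}[1]{\ (\operatorname{mod}\, #1)}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\Av{\operatorname{Av}}
\def\eps{\varepsilon}

\begin{document}

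\title{Prime tuples up to logarithmic factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The work of Green, Tao and Ziegler counts prime values of every system of linear forms of finite complexity. It does not reach the systems $n+h_1,\dots,n+h_k$ of the Hardy--Littlewood prime tuples conjecture. We prove an approximation to that conjecture for every $k$. There are constants $W$ and $C$, depending only on $k$, such that whenever $h_1,\dots,h_k$ are congruent modulo $W$ there are infinitely many $n$ with
\[ n+h_i = s_ip_i, \qquad p_i \text{ prime}, \qquad s_i \leq \log^C n \qquad (1 \leq i \leq k). \]
All of the $n+h_i$ may at the same time be taken to be sums of two squares. This proves the qualitative $k$-tuples conjecture for sums of two squares for all such tuples. In particular, for each $k$ the sums of two squares contain infinitely many $k$-term progressions with one fixed common difference. The results are unconditional. They rest on a relative Szemer\'edi theorem for an unstructured family of configurations in an abelian group, which we apply multiplicatively to shifted primes.
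\end{abstract}

\maketitle

\section{Introduction}

Let $H=\{h_1,\dots,h_k\}$ be a set of $k$ integers. The \emph{prime tuples conjecture} predicts that infinitely many translates $n+H$ consist of primes, unless $H$ meets every residue class to some prime modulus. It is not known for any specified $H$ with $k \geq 2$. A weaker request is that, for some fixed $j \geq 1$, infinitely many translates of the dilate $jH$ should consist of primes. This too is open for every specified $H$ with $k \geq 3$, for instance $H=\{0,1,2\}$. We begin with three ways of relaxing the problem further.

Here and below $[N]$ is the set of positive integers up to $N$, and $\E$ denotes an average or an expectation. An integer is \emph{$P$-smooth} if none of its prime factors exceeds $P$. The letters $p$ and $\ell$ are reserved for primes.

\begin{example}[Growing dilates]
If $j$ is allowed to vary with $n$, then the forms $n+jh_i$ make up a system of finite complexity in the sense of \cite{gt-linear}, and the primes contain infinitely many sets $n+jH$ by \cite{gt-ap}. The quadratic uniformity of the M\"obius function \cite{gt-quad} leads to an asymptotic for their number when $k=4$, and \cite{gt-linear,gt-mobius,gtz} give one for all $k$. One can take $j$ as small as a power of $\log n$ \cite{tz-narrow,shao}, but these methods do not give a bounded $j$.
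\end{example}

\begin{example}[Patterns of unknown shape]\label{ex-maynard}
Zhang's theorem \cite{zhang} gives a bounded $j$ for $H=\{0,1\}$. The sieve of Maynard and Tao \cite{maynard} shows that any sufficiently large admissible set has \emph{some} subset of size $k$ for which the prime tuples conjecture holds. However, it finds only about $\log K$ primes among $K$ forms. This is far too few to force a prescribed shape, such as a three-term progression.
\end{example}

\begin{example}[Large cofactors]
Fix $\eps>0$. The integers $n=sp$ with $s \leq n^{\eps}$ have positive density. By Szemer\'edi's theorem they contain infinitely many translates of $jH$, for some $j$ depending on $H$ and $\eps$. This argument needs $s$ to range up to a power of $n$. If we insist that $s \leq \log^C n$, then the density in $[N]$ drops to about $\log\log N/\log N$, barely more than that of the primes.
\end{example}

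Our main result gives a prescribed shape, a bounded dilate and logarithmic cofactors, all at once. It also controls the residue class of every prime factor.

\begin{maintheorem}
Let $k \geq 2$ and $q \geq 1$. There are integers $J$ and $r$, depending only on $k$ and $q$, with the following property. Let $h_1,\dots,h_k$ be distinct integers, and let $N$ be large in terms of these and $q$. Then there are a sum of two squares $j \in [J]$ and at least $Ne^{-\sqrt{\log N}}$ integers $n \in [N]$ such that
\[ n+jh_i = p_i\, \ell_{i,1}\cdots \ell_{i,r} \qquad (1 \leq i \leq k), \]
where all the $p_i$ and $\ell_{i,t}$ are primes congruent to $1 \md q$, and $\ell_{i,t} \leq \log n$.
\end{maintheorem}

Since $J$ does not depend on the shifts, the dilation can be traded for a congruence.

\begin{corollary}[Prime tuples, and tuples of sums of two squares]\label{cor}
For every $k \geq 2$ there are positive integers $W$ and $C$ with the following property. If $h_1,\dots,h_k$ are distinct and congruent modulo $W$, and $N$ is large, then for $\gg_k Ne^{-\sqrt{\log N}}$ integers $n \in [N]$ both of the following hold.
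\begin{itemize}
\item[(i)] Each $n+h_i$ is a prime multiplied by a positive integer of size at most $\log^C n$.
\item[(ii)] Each $n+h_i$ is a sum of two squares.
\end{itemize}
\end{corollary}

\begin{proof}
Take $q=4$ in the Main Theorem, put $C=r+1$, and let $W$ be the product of the sums of two squares in $[J]$. Write $h_i=h_1+Wh_i'$, and apply the theorem to the $h'_i$ with $N/2W$ in place of $N$. For each resulting integer $n'$ put $n=(W/j)n'-h_1$. Then $n+h_i=(W/j)(n'+jh_i')$, and both factors are sums of two squares.
\end{proof}

\begin{remarks}
The analogue of the prime tuples conjecture for sums of two squares was formulated by Freiberg, Kurlberg and Rosenzweig \cite{fkr}. Its qualitative form for $k \leq 3$ is a theorem of Hooley \cite{hooley}, proved with ternary quadratic forms in answer to a question of Littlewood, and \cite{fkr} records it as open for $k \geq 4$. Some special tuples are easy, such as tuples of squares, and tuples of unknown shape can be found as in Example \ref{ex-maynard}. Part (ii) covers every tuple of every length, subject to the congruence modulo $W$. We know of no earlier proof that there are infinitely many $k$-term progressions of fixed difference as in (ii) for all $k$, or as in (i) even for $k=3$. The conjecture is also the subject of the very recent preprint \cite{sots}. We have seen only excerpts of it and cannot give a detailed comparison.

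We should be clear about what is not proved. We do not remove the cofactors, so the prime tuples conjecture itself remains open. We do not remove the congruence modulo $W$, and our lower bound is smaller than the expected order of magnitude. The constants come from a compactness argument and are not explicit.
\end{remarks}

The proof starts from the identity
\begin{equation}\label{identity}
y+m+v = (m+v)\Big(\frac{y}{m+v}+1\Big).
\end{equation}
We take $y$ to be divisible by high powers of the primes up to $P$, where $P$ is a small power of $\log y$. We let $m$ run over small integers for which the numbers $m+v$ are all $P$-smooth. It is then enough to make several of the numbers $y/(m+v)+1$ prime, which is a question about \emph{multiplicative} configurations in the shifted primes. The point of using smooth numbers is that the supply of $m$ can exceed any fixed power of $\log y$, while the divisibility imposed on $y$ stays within the range of the prime number theorem in progressions.

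The difficulty is that the vectors $(m+v)_v$ have no useful multiplicative structure as $m$ varies. The relative Szemer\'edi theorems of \cite{gt-ap,cfz} need the configurations to be parametrised by a group or a box, and so do not apply. Most of the paper is spent on a substitute, Theorem \ref{transfer}, which asks only that there be enough configurations. We state it in \S \ref{reduction-sec}, together with its arithmetic consequence, Proposition \ref{lift}, and deduce the Main Theorem by applying that proposition twice. Theorem \ref{transfer} is proved in \S\S \ref{gvn-sec}--\ref{model-sec} and Proposition \ref{lift} in \S \ref{lift-sec}. Standard material is collected in two appendices.

Several ideas are borrowed. Identities of the type \eqref{identity} are familiar from work on consecutive integers \cite{hb,ggpy}. Multiplicative configurations in the shifted primes, namely geometric progressions, are the subject of the recent preprint \cite{geometric}. Sieve majorants, the $W$-trick and dual functions come from \cite{gt-ap,gt-linear}, and the use of the essential boundedness of dual functions is as in the densification method of \cite{cfz}. Majorants of increasing order appear in \cite{tz-multi,fox-zhao}, and \cite{tz-multi} also passes to a limiting dynamical system. The iteration in \S \ref{gvn-sec} is in the tradition of \cite{pet,manners}, and the ergodic theory is that of Host and Kra \cite{hk,host}.

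\section{A technical reduction}\label{reduction-sec}

For a finite set $H \subset \Z$ and $J \geq 1$, define the \emph{window}
\[ V_J(H) := \Big\{ \sum_{h \in H} n_hh : n_h \in \Z,\ |n_h| \leq 2J \Big\}. \]
Note that $V_J(jH)=jV_J(H)$.

\begin{definition}[Systems]\label{system-def}
Let $V$ be a finite set, $J \in \N$ and $\kappa:\N \to [1,\infty)$. A \emph{$(\kappa,J)$-system on $V$} consists of a finite abelian group $G$, finite non-empty sets $U$ and $\cM$, and functions
\[ a_v:\cM \to G, \qquad f_v:U \times G \to [0,\infty) \qquad (v \in V) \]
with the following properties.
\begin{itemize}
\item[(a)] (Non-degeneracy) If $v \neq v'$ then $a_v-a_{v'}$ is injective.
\item[(b)] (Density) $\E_{u \in U,g \in G}f_v(u,g) \geq 1$ for all $v$.
\item[(c)] (Majorants) For each $K \in [J]$ there are functions $\nu^K_v:U \times G \to [\frac12,\infty)$ with $f_v \leq \kappa(K)\nu_v^K$, such that for $0 \leq t \leq K$, $v_1,\dots,v_t \in V$ and $g_1,\dots,g_t \in G$ the average
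\[ \E_{u \in U}\, \nu^K_{v_1}(u,g_1)\cdots\nu^K_{v_t}(u,g_t) \]
is at most $|\cM|/J$, and is within $1/J$ of $1$ when the $g_i$ are distinct.
\end{itemize}
\end{definition}

The constant $\kappa(K)$ must be allowed to grow, since a sieve which handles more linear forms has a lower level.

\begin{theorem}[Relative Szemer\'edi theorem for unstructured families]\label{transfer}
For every $k \geq 2$ and every $\kappa$ there is a $J$ with the following property. Let $H \subset \Z$ have size $k$, and take any $(\kappa,J)$-system on $V=V_J(H)$. Then there are $x \in \Z$ and a sum of two squares $j \in [J]$ such that $x+jH \subset V$ and
\begin{equation}\label{count}
\E_{u \in U,\, g \in G,\, m \in \cM} \prod_{v \in x+jH} f_v\big(u,g+a_v(m)\big) \geq 1/J.
\end{equation}
\end{theorem}

Given $q$, let $\cE_r(X)$ be the set of products of exactly $r$ primes, each congruent to $1 \md q$ and lying in $[X^{1/2r},X^{2/r}]$. Theorem \ref{transfer} turns smooth tuples at one scale into tuples with factors in $\cE_r(X)$ at a much larger scale.

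\begin{proposition}[Lifting smooth tuples]\label{lift}
Let $k \geq 2$ and $q,r \geq 1$. There are integers $J$ and $A$, depending only on $k,q,r$, with the following property. Let $H \subset \Z$ have size $k$, let $P$ be large in terms of $H,q,r$, and put $V=V_J(H)$ and $X=\exp(P^{10})$.

Let $B \leq P^{1/2}$ be a $\sqrt{\log P}$-smooth positive multiple of $q$. For $v \in V$ let $b_v \in [P]$ have all its prime factors dividing $B$. Let $\cM$ be a set of integers, and assume the following.
\begin{itemize}
\item[(i)] For some integer $y_0$, every $y_0+b_v$ is coprime to $B$ and congruent to $1 \md q$.
\item[(ii)] For $m \in \cM$ and $v \in V$ we have $m+v=b_vs_v(m)$, where $s_v(m) \in [e^{\sqrt P}]$ is $P$-smooth and congruent to $1 \md B$.
\item[(iii)] For each prime $\ell>\sqrt{\log P}$, at least $P^A$ elements $m \in \cM$ satisfy $\ell \nmid \prod_v s_v(m)$.
\end{itemize}
Then there are a sum of two squares $j \in [J]$, integers $s_h$ \textup{(}$h \in H$\textup{)} chosen from among the $s_v(m)$, and $\gg_{k,q,r} X/\log^kX$ integers $n \in [Xe^{P^4}]$ such that
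\[ n+jh=s_he_h(n), \qquad e_h(n) \in \cE_r(X) \qquad (h \in H). \]
If every $b_v$ equals $1$, then in addition each $e_h(n)$ is congruent to $1$ modulo every prime dividing $\prod_{h' \in H}s_{h'}$.
\end{proposition}

One application of this proposition produces primes with small cofactors. To control the prime factors of the cofactors we use two. The first manufactures the cofactors for the second.

\begin{proof}[Proof of the Main Theorem assuming Proposition \ref{lift}]
Let $J_2,A_2$ be the constants of the proposition for $(k,q,1)$, and put
\[ r:=2A_2+2, \quad K:=(4J_2+1)^k, \quad W_0:=(qK!)^2, \quad V_2:=V_{J_2}(W_0H), \]
where $H=\{h_1,\dots,h_k\}$. Thus $2 \leq |V_2| \leq K$. Let $J_1,A_1$ be the constants for $(|V_2|,q,r)$, and put $V_1:=V_{J_1}(V_2)$. All these constants, and $|V_1|$, are bounded in terms of $k$ and $q$. Define scales by
\[ P_2^{10}+P_2^4=\log N, \qquad X_1=P_2^{r/2}, \qquad X_i=\exp(P_i^{10}) \quad (i=1,2). \]

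\emph{Step 0: smooth tuples.} Let $M:=P_1^{A_1+1}$, and let $\mathcal S$ be the set of $P_1$-smooth integers in $[M]$ which are congruent to $1 \md q$. For fixed $u$, the $M^{1/u}$-smooth integers up to $M$ have positive asymptotic density in each fixed reduced residue class \cite{buchstab}, so $|\mathcal S| \gg_{k,q} M$. Apply Lemma \ref{recurrence} to the events
\[ \Big\{ m \in [M] : m+\sum_{v \in V_1}n_vv \in \mathcal S \Big\}. \]
We obtain a perfect square $j_0$, with $1 \leq j_0 \ll_{k,q}1$, and a set $\cM_1$ of $\gg_{k,q} M$ integers $m$ with $m+j_0V_1 \subset \mathcal S$.

\emph{Step 1: the cofactors.} Apply Proposition \ref{lift} with the parameter $r$ to the pattern $j_0V_2$, whose window is $j_0V_1$. We take $P=P_1$, $B=q$, $b_v=1$, $y_0=0$ and $\cM=\cM_1$. Hypotheses (i) and (ii) are clear. Hypothesis (iii) holds because a prime $\ell>\sqrt{\log P_1}$ excludes only $O(M/\ell)=o(M)$ values of $m$. We obtain a sum of two squares $j_1 \leq J_1$. Put
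\[ V:=j_1j_0V_2=V_{J_2}(j_1j_0W_0H). \]
After renaming, the conclusion is that there are $P_1$-smooth integers $b_v \in [M]$ and a set $\cM_2 \subset [X_1^{1+o(1)}]$ of size $X_1^{1-o(1)}$ with
\[ m+v=b_vs_v(m), \qquad s_v(m) \in \cE_r(X_1) \qquad (m \in \cM_2,\ v \in V). \]
Moreover $s_v(m) \equiv 1 \md B$, where $B$ is now the least common multiple of $q$ and the primes dividing $\prod_v b_v$.

\emph{Step 2: the primes.} We check that these data satisfy the hypotheses of the proposition with $P=P_2$. We have $P_1 \ll (\log P_2)^{1/10}$, and $B$ and the $b_v$ are $P_1$-smooth and of size $P_1^{O(1)}$, so they are small enough. Hypothesis (ii) holds since $X_1^{2/r}=P_2$. A prime dividing some $s_v(m)$ is at least $X_1^{1/2r}$, so it excludes at most $X_1^{1-1/2r+o(1)}$ values of $m$. Since $X_1=P_2^{A_2+1}$, this gives (iii).

For (i), fix $m \in \cM_2$ and note that $b_v \equiv m+v \md B$. We choose $y_0$ by the Chinese remainder theorem. First require $y_0+m \equiv 1 \md{W_0}$. As $V \subset W_0\Z$, this deals with $q$ and with the primes dividing $(B,W_0)$. Any other prime $\ell \mid B$ exceeds $K \geq |V|$, so we can require $y_0+m \notin -V \md \ell$.

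Now apply the proposition, with $1$ in place of $r$, to the pattern $j_1j_0W_0H$. It gives a sum of two squares $j_2 \leq J_2$. Then $j:=j_2j_1j_0W_0$ is a sum of two squares bounded in terms of $k$ and $q$. There are $\gg Ne^{-P_2^4}P_2^{-10k}$ integers $n \in [N]$ for which each $n+jh_i$ is an element of $\cE_r(X_1)$ times a prime in $\cE_1(X_2)$. This count exceeds $Ne^{-\sqrt{\log N}}$. Finally $n \gg X_2^{1/2}$, so the $r$ small primes are at most $P_2 \leq \log n$.
\end{proof}

\section{A generalised von Neumann inequality}\label{gvn-sec}

The first step towards Theorem \ref{transfer} is to show that a majorant behaves like the constant $1$ in averages of the type \eqref{count}. The usual proof adds common differences together, which we cannot do. We add independent copies of the whole configuration to the base point instead.

\begin{proposition}\label{gvn}
Let $t \geq 0$, put $K(t):=(t+1)2^{2^t}$, and let $0<\tau \leq \eta \leq 1$. Let $G$ be a finite abelian group, $U$ a finite non-empty set, and $z=(z_0,\dots,z_t)$ a random element of $G^{t+1}$ such that
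\[ \PP(z_i-z_{i'}=g) \leq \tau \qquad (i \neq i',\ g \in G). \]
Let $\nu_0,\dots,\nu_t:U \times G \to [0,\infty)$. Suppose that every average $\E_u \prod_c \nu_{i_c}(u,g_c)$ with at most $K(t)$ factors is at most $\eta/\tau$, and is within $\eta$ of $1$ when the $g_c$ are distinct. If $|F_i| \leq \nu_i$ for $1 \leq i \leq t$, then
\begin{equation}\label{gvn-eq}
\E_{u,g,z}\,(\nu_0-1)(u,g+z_0)\prod_{i=1}^t F_i(u,g+z_i) \ll_t \eta^{2^{-2^t}}.
\end{equation}
\end{proposition}

\begin{proof}
For a finite set $I$, take independent copies $z^\iota$ ($\iota \in I$) of $z$. To a \emph{word} $w \in \{0,\dots,t\}^I$ attach the random element
\[ g_w:=g+\sum_{\iota \in I}z^\iota_{w_\iota}. \]
If $w_\iota \neq w'_\iota$, then conditioning on everything but $z^\iota$ shows that $\PP(g_w=g_{w'}) \leq \tau$. Hence for any set of at most $K(t)$ distinct words, and any indices $i(w)$,
\begin{equation}\label{words}
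\E\prod_w \nu_{i(w)}(u,g_w)=1+O_t(\eta).
\end{equation}
A \emph{diagram} is a set of distinct words $w$, each labelled with a function $\Phi_w$ which is $\nu_0-1$, some $F_i$ or some $\nu_i$. Its \emph{value} is $\E\prod_w\Phi_w(u,g_w)$. The left-hand side of \eqref{gvn-eq} is the value of a diagram with $|I|=1$ and words $0,1,\dots,t$.

Let $\iota \in I$ and $1 \leq l \leq t$, and suppose that no word labelled $\nu_0-1$ has $w_\iota=l$. The \emph{move} $(\iota,l)$ adjoins a new position $\iota'$ to $I$, and changes the words in the positions $(\iota,\iota')$ only, as follows.
\begin{itemize}
\item A word with $w_\iota=l$ becomes one word, reading $(l,l)$. If its label was $F_i$, the label becomes $\nu_i$.
\item A word with $w_\iota=a \neq l$ becomes two words, reading $(a,l)$ and $(l,a)$. Both keep the old label.
\end{itemize}
The new words are distinct. We claim that, if the old diagram has at most $K(t)$ words, then the old and new values $S,S'$ satisfy
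\begin{equation}\label{move}
S^2 \ll_t S'.
\end{equation}
To see this, replace $g$ by $g-z_l^\iota$. The product $\Pi_1$ over the words with $w_\iota=l$ is then independent of $z^\iota$, and is bounded in magnitude by the corresponding product $\Pi_1^+$ of majorants. Let $\Pi_2$ be the product over the other words. By Cauchy--Schwarz,
\[ S^2 \leq \E\,\Pi_1^+ \cdot \E\big[\Pi_1^+\,(\E_{z^\iota}\Pi_2)^2\big]. \]
The first factor is $O_t(1)$ by \eqref{words}. In the second, expand the square using a new copy $z^{\iota'}$ and replace $g$ by $g+z_l^\iota+z_l^{\iota'}$. The result is $S'$, and this proves \eqref{move}.

We now play rounds $l=1,\dots,t$. In round $l$ we make the move $(\iota,l)$ once for each position $\iota$ present at the start of that round. We claim that at the start of round $l$:
\begin{itemize}
\item[($\alpha$)] no word is labelled $F_i$ with $i<l$, and for $i \geq l$ every word labelled $F_i$ contains the letter $i$;
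\item[($\beta$)] some word is labelled $\nu_0-1$, and all such words use only letters less than $l$.
\end{itemize}
Both are true for $l=1$. Suppose they hold for $l$. During the round, an old position $\iota$ is untouched until the move $(\iota,l)$. So by ($\beta$) every move is permitted. By ($\alpha$), a word labelled $F_l$ has the letter $l$ in some old position $\iota$, and after the move $(\iota,l)$ none of its descendants is labelled $F_l$. A move never removes a letter from a word and introduces only the letter $l$. Hence ($\alpha$) and ($\beta$) hold for $l+1$.

Each round doubles $|I|$, so there are $2^t-1$ moves in all, and there are never more than $K(t)$ words. The final diagram has only the labels $\nu_i$ and $\nu_0-1$, and the latter occurs. Expanding and using \eqref{words}, we see that the main terms cancel, so its value is $O_t(\eta)$. The result follows from \eqref{move}.
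\end{proof}

\section{The relative theorem, I: a limiting system}\label{limit-sec}

Fix $k$ and $\kappa$, and suppose that Theorem \ref{transfer} is false. Then for each $J$ there are a set $H=\{h_1,\dots,h_k\}$ and a $(\kappa,J)$-system on $V=V_J(H)$ for which \eqref{count} always fails. We suppress the dependence on $J$. In this section $o(1)$ refers to $J \to \infty$, and we pass freely to subsequences.

\emph{Sites.} Write $h=(h_1,\dots,h_k)$. We may assume that, for each $n \in \Z^k$, the equation $n \cdot h=0$ holds either for all large $J$ or for no large $J$. Let $\Gamma$ be the quotient of $\Z^k$ by the subgroup of $n$ of the first kind. Then $\Gamma$ is torsion-free, and the images $e_1,\dots,e_k \in \Gamma$ of the basis vectors are distinct. For $\xi \in \Gamma$ fix a representative $n$ and put $\bar\xi:=n \cdot h$. On any fixed finite subset of $\Gamma$, the map $\xi \mapsto \bar\xi$ is additive and injective once $J$ is large.

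Choose $n \in \{-J,\dots,J\}^k$, $u \in U$, $g \in G$ and $m \in \cM$ uniformly and independently, and put $x:=n \cdot h$. For fixed $\xi$ and large $J$ we have a random point
\[ \pi_\xi:=\big(x+\bar\xi,\ u,\ g+a_{x+\bar\xi}(m)\big) \in Y:=V \times U \times G. \]
We regard $f$ and $\nu^K$ as functions on $Y$.

\emph{Monomials.} By a \emph{bounded function} we mean a sequence of functions $\theta:Y \to \R$, one for each $J$, with a common bound. A \emph{monomial} is an expression
\[ F=\prod_{\xi \in E}\theta_\xi(\pi_\xi), \]
where $E \subset \Gamma$ is finite and each $\theta_\xi$ is either $f$ or a bounded function. Its \emph{degree} is $|E|$. We say that it is \emph{bounded} if $f$ does not occur, and \emph{punctured} if $0 \notin E$. Since $\nu^K \geq \frac12$, for each fixed $K$ we have $\theta_\xi \ll \nu^K$.

By (a) and (c) of Definition \ref{system-def}, $\E(|F| \mid x)=O(1)$ uniformly in $x$. Adding a fixed $\bar\xi$ to $x$ changes the law of $x$ by $o(1)$ in total variation. Therefore translating $E$ changes $\E F$ by $o(1)$. We refer to this as \emph{stationarity}.

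For a punctured monomial $F$ we have $\E(F \mid \pi_0)=\widetilde D_F(\pi_0)$, where
\begin{equation}\label{dual}
\widetilde D_F(x,u,g):=\E_m\prod_{\xi \in E}\theta_\xi\big(x+\bar\xi,\,u,\,g+z_\xi(m)\big), \qquad z_\xi:=a_{x+\bar\xi}-a_x.
\end{equation}
We set $\widetilde D_F=0$ wherever this formula is undefined. Fix $x$, and let $m,m'$ be independent. By (a), any two members of the list
\begin{equation}\label{list}
0, \qquad z_\xi(m), \qquad z_\xi(m') \qquad (\xi \text{ in a fixed finite subset of } \Gamma \setminus \{0\})
\end{equation}
have a difference which takes each value with probability at most $1/|\cM|$.

Let $\widetilde D^+$ be the expression \eqref{dual} with every $\theta_\xi$ replaced by $\nu^{2|E|}$. By (c) and the last observation, the first two moments of $\widetilde D^+(\pi_0)$ are $1+o(1)$. Also $|\widetilde D_F| \leq C_F\widetilde D^+$, where $C_F$ depends only on $\kappa$, on $|E|$ and on the bounds for the bounded factors of $F$. Let $D_F$ be the truncation of $\widetilde D_F$ to $[-C_F,C_F]$. This is a bounded function, and $|\widetilde D_F-D_F| \leq C_F|\widetilde D^+-1|$. Hence
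\begin{equation}\label{truncate}
\E\,|\widetilde D_F(\pi_0)-D_F(\pi_0)|^2=o(1).
\end{equation}

Let $\cB$ be the smallest $\mathbb Q$-algebra of bounded functions which contains $1$, and which contains $D_F$ whenever $F$ is a punctured monomial with factors in $\cB \cup \{f\}$. It is countable. From now on all monomials have their factors in $\cB \cup \{f\}$. We may assume that
\[ \E_\infty F:=\lim_{J \to \infty}\E F \]
exists for all of them, and we extend $\E_\infty$ to real linear combinations. By (b) and the failure of \eqref{count},
\begin{equation}\label{failure}
\E_\infty f(\pi_0) \geq 1, \qquad \E_\infty\prod_{i=1}^kf(\pi_{je_i})=0
\end{equation}
for every sum of two squares $j \geq 1$.

\emph{The limit.} Let $\Sigma:=\prod_{\theta \in \cB}[-\sup|\theta|,\sup|\theta|]$ and $\Omega:=\Sigma^\Gamma$. This is a compact metrisable space on which $\Gamma$ acts by shifts $S^\xi$. The laws of the arrays $(\theta(\pi_\xi))_{\theta,\xi}$ converge to a probability measure $\sigma$ on $\Omega$, which is invariant by stationarity. Let $\cX$ be the $\sigma$-algebra generated by the coordinates at the site $0$.

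We identify $\theta \in \cB$ with the corresponding coordinate at the site $0$, and a bounded monomial $F$ with the function $\prod_\xi \theta_\xi \circ S^\xi$. This respects sums and products almost everywhere, and $\E_\infty F=\int F\,d\sigma$. By the Stone--Weierstrass theorem, every continuous function of the coordinates at $0$ is an $L^\infty(\sigma)$-limit of elements of $\cB$. So for each $p<\infty$, $\cB$ is dense in $L^p(\cX)$, and similarly the bounded monomials span a dense subspace of $L^p(\sigma)$. By \eqref{truncate}, for punctured $F$ we have
\begin{equation}\label{bounded-root}
\E_\infty[\theta(\pi_0)F]=\int\theta D_F\,d\sigma \qquad (\theta \in \cB).
\end{equation}
In particular $D_F=\E(F \mid \cX)$ when $F$ is also bounded.

The unbounded function $f$ has no counterpart on $\Omega$. Proposition \ref{gvn} supplies a replacement for it, up to any given degree.

\begin{lemma}[Square-integrable models]\label{models}
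For each $R \geq 1$ there is $\phi_R \in L^2(\cX)$ such that
\[ \E_\infty[f(\pi_0)F]=\int\phi_RD_F\,d\sigma \]
for every punctured monomial $F$ of degree at most $R$. If $F$ is also bounded, this equals $\int\phi_RF\,d\sigma$.
\end{lemma}

\begin{proof}
Put $K:=K(2R)$ and $\nu:=\nu^K$. Let $F,F'$ be two such monomials, and condition on $x$. By \eqref{dual}, the expectation of $(\nu-1)\widetilde D_F\widetilde D_{F'}$ at $\pi_0$ is a bounded multiple of an average \eqref{gvn-eq}, with $t \leq 2R$ and with shifts taken from the list \eqref{list}. Proposition \ref{gvn}, with $\tau=1/|\cM|$ and $\eta=1/J$, shows that it is $o(1)$ uniformly in $x$.

Now let $\widetilde D=\sum_ic_i\widetilde D_{F_i}$ be a fixed real linear combination, with the $F_i$ as in the statement. Evaluating all functions at $\pi_0$, we have
\[ |\E f\widetilde D|^2 \leq \kappa(K)^2\,\E\nu \cdot \E\nu\widetilde D^2=\kappa(K)^2\,\E\widetilde D^2+o(1). \]
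Using \eqref{truncate}, we obtain in the limit
\[ \Big|\sum_ic_i\,\E_\infty[f(\pi_0)F_i]\Big| \leq \kappa(K)\Big\|\sum_ic_iD_{F_i}\Big\|_{L^2(\sigma)}. \]
Thus $D_F \mapsto \E_\infty[f(\pi_0)F]$ extends to a well-defined bounded linear functional on a subspace of $L^2(\cX)$. The Riesz representation theorem gives $\phi_R$.
\end{proof}

\section{The relative theorem, II: a non-negative model}\label{model-sec}

We do not know that $\phi_R$ is non-negative, and our bound for its norm grows with $R$. We shall see that both problems disappear on projecting to a characteristic factor.

Let $d:=k(k-1)$, and let $\gamma_1,\dots,\gamma_d$ list the differences $e_i-e_{i'}$ with $i \neq i'$. Let $\sigma^*$ and $\cZ$ be the box measure and the $\sigma$-algebra attached to $S^{\gamma_1},\dots,S^{\gamma_d}$; see Appendix \ref{ergodic-app}. The formula \eqref{box} for $\sigma^*$ involves the sites $\sum_l\epsilon_ln_l\gamma_l$. Since $\Gamma$ is torsion-free, for each $\epsilon \neq 0$ those $n$ for which this site lies in a given finite set contribute nothing to the iterated limit. Indeed, if $l$ is least with $\epsilon_l=1$, then for fixed $n_{l+1},\dots,n_d$ only finitely many $n_l$ are affected.

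Put $R_0:=2^d$, $\phi:=\phi_{R_0}$ and
\[ \tilde f:=\E(\phi \mid \cZ). \]
Taking $F=1$ in Lemma \ref{models} and using \eqref{failure}, we have $\int\tilde f\,d\sigma \geq 1$.

\begin{lemma}[The projection does not depend on the degree]\label{stable}
We have $\E(\phi_R \mid \cZ)=\tilde f$ for all $R \geq R_0$.
\end{lemma}

\begin{proof}
The function $\psi:=\phi_R-\phi \in L^2(\cX)$ is orthogonal to every bounded punctured monomial of degree at most $2^d$. For $0 \leq l \leq d$, consider the assertion that
\begin{equation}\label{vanish}
\int\psi(\omega_0)\prod_{\epsilon \neq 0}F_\epsilon(\omega_\epsilon)\,d\sigma^*=0
\end{equation}
whenever the $F_\epsilon$ lie in $L^\infty(\sigma)$, and those with $\epsilon_1=\dots=\epsilon_l=0$ are $\cX$-measurable. For $l=0$ it follows from \eqref{box} when all the $F_\epsilon$ lie in $\cB$, and then in general by density.

Assume the assertion for $l-1$, and take functions $F_\epsilon$ as permitted for $l$. Let $\Pi$ be the product of the factors in \eqref{vanish} on the face $\epsilon_l=0$, including $\psi$, and let $\Pi'$ be the product on the opposite face. The integral is $\langle\Pi,\Pi'\rangle_l$, where $\langle\cdot,\cdot\rangle_l$ is the positive semidefinite form of Theorem \ref{host-thm}(ii).

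Consider $\langle\Pi,\Pi\rangle_l$. It has the shape \eqref{vanish}, and all its functions with $\epsilon_1=\dots=\epsilon_{l-1}=0$ are $\cX$-measurable. All the $F_\epsilon$ in it are bounded except for the one at the $l$-th basis vector, which is a second copy of $\psi$. Approximating that copy in $L^2$ by its truncations and using the assertion for $l-1$, we get $\langle\Pi,\Pi\rangle_l=0$. By Cauchy--Schwarz $\langle\Pi,\Pi'\rangle_l=0$, which closes the induction.

When $l=d$ there is no measurability condition left. So $\psi$ is orthogonal to all box duals, and $\E(\psi \mid \cZ)=0$ by Lemma \ref{box-duals}.
\end{proof}

\begin{lemma}[Positivity]\label{positive}
We have $\tilde f \geq 0$ almost everywhere.
\end{lemma}

\begin{proof}
Consider the box dual of bounded monomials $F_\epsilon$. By \eqref{box} it is an iterated weak limit of averages of products of translates of the $F_\epsilon$. These products are uniformly bounded monomials of bounded degree, and those which are not punctured may be replaced by $0$. Convex sets in $L^2$ have the same weak and strong closures. So the box dual is the $L^2$-limit of a uniformly bounded sequence of linear combinations of bounded punctured monomials of bounded degree.

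The same is then true of any real polynomial $\Phi$ in finitely many such duals. Let $\Phi_n \to \Phi$ be such a sequence, and let $R \geq R_0$ bound the degrees which occur in the $\Phi_n^2$. Since $\Phi$ is $\cZ$-measurable, Lemmas \ref{stable} and \ref{models} give
\[ \int\tilde f\,\Phi^2\,d\sigma=\int\phi_R\Phi^2\,d\sigma=\lim_n\int\phi_R\Phi_n^2\,d\sigma=\lim_n\E_\infty[f(\pi_0)\Phi_n^2] \geq 0. \]
By Lemma \ref{box-duals} these duals generate $\cZ$, so the polynomials $\Phi$ are dense in $L^4(\cZ)$. Hence $\int_A\tilde f\,d\sigma \geq 0$ for every $A \in \cZ$.
\end{proof}

Choose $\delta>0$ so that $A:=\{\tilde f \geq \delta\}$ has measure at least $\delta$, and let $C_0,c_0$ be the constants of Lemma \ref{recurrence} for $k$ and $\delta$. Let $j=c^2p$, where $c$ is uniform in $[C_0]$ and $p$ is a uniform prime up to $N$ with $p \equiv 1 \md 4$. Thus $j$ is a sum of two squares. Let $\omega$ have law $\sigma$. Along some sequence $N \to \infty$, the law of $(S^{je_1}\omega,\dots,S^{je_k}\omega)$ converges to a measure $\lambda$ on $\Omega^k$. We write $\Av_j$ for the limit of the averages over $j$ along this sequence. All the marginals involved equal $\sigma$, and so
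\begin{equation}\label{joining}
\int\prod_{i=1}^kF_i(\omega_i)\,d\lambda=\Av_j\int\prod_{i=1}^kF_i \circ S^{je_i}\,d\sigma
\end{equation}
for all $F_i \in L^\infty(\sigma)$, and not merely for continuous ones.

For each $p$, apply Lemma \ref{recurrence} to the events $S^{-p(n_1e_1+\dots+n_ke_k)}A$. Averaging over $c$ and $p$, we find that
\begin{equation}\label{lower}
\lambda(A^k) \geq c_0/C_0>0.
\end{equation}

\begin{lemma}[Counting lemma]\label{counting}
For $0 \leq l \leq k$ and $\theta_1,\dots,\theta_l \in \cB$ we have
\[ \Av_j\,\E_\infty\Big[\prod_{i \leq l}\theta_i(\pi_{je_i})\prod_{i>l}f(\pi_{je_i})\Big]=\int\prod_{i \leq l}\theta_i(\omega_i)\prod_{i>l}\tilde f(\omega_i)\,d\lambda, \]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
For $l=k$ this is \eqref{joining}. Assume it for some $l \geq 1$, and fix $\theta_1,\dots,\theta_{l-1}$. Define $D \in L^1(\sigma)$ by
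\[ D(\omega_l):=\E_\lambda\Big(\prod_{i<l}\theta_i(\omega_i)\prod_{i>l}\tilde f(\omega_i) \Bigm| \omega_l\Big), \]
and define $D^+$ in the same way with each $\theta_i$ replaced by $1$. By Lemma \ref{positive} we have $|D| \ll D^+$.

If $\Theta$ is bounded and $\E(\Theta \mid \cZ)=0$, then $\int\Theta D\,d\sigma=0$. This follows from \eqref{joining} and Lemma \ref{characteristic} when $\tilde f$ is replaced by a truncation, and then in general by dominated convergence. Hence $D$ is $\cZ$-measurable, and so is $D^+$.

Next consider the punctured monomials
\[ F_j:=\prod_{i<l}\theta_i(\pi_{j(e_i-e_l)})\prod_{i>l}f(\pi_{j(e_i-e_l)}), \]
which have degree $k-1 \leq R_0$. The functions $D_{F_j}$ are bounded uniformly in $j$. By stationarity, \eqref{bounded-root} and the inductive hypothesis,
\[ \Av_j\int\theta D_{F_j}\,d\sigma=\int\theta D\,d\sigma \qquad (\theta \in \cB). \]
So every weak limit point in $L^2(\cX)$ of the averages of the $D_{F_j}$ equals $\E(D \mid \cX)$. Thus $\E(D \mid \cX)$ is bounded, and is the weak limit of these averages. In the same way $\E(D^+ \mid \cX)$ is bounded, whence $\int|\phi|D^+\,d\sigma<\infty$.

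By stationarity and Lemma \ref{models}, the left-hand side of the claim for $l-1$ is therefore
\[ \Av_j\int\phi D_{F_j}\,d\sigma=\int\phi\,\E(D \mid \cX)\,d\sigma=\int\phi D\,d\sigma=\int\tilde fD\,d\sigma. \]
This is the right-hand side for $l-1$. It converges absolutely because $\int\tilde fD^+\,d\sigma \leq \int|\phi|D^+\,d\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Take $l=0$ in Lemma \ref{counting}. The left-hand side is zero by \eqref{failure}. By Lemma \ref{positive} and \eqref{lower}, the right-hand side is at least $\delta^kc_0/C_0$. This contradiction proves the theorem.
\end{proof}

\section{Lifting smooth tuples}\label{lift-sec}

It remains to prove Proposition \ref{lift}. We build a system from the data of that proposition, in which $G$ models the multiplicative group generated by the primes up to $P$. The constants $J$ and $A$ will be chosen on the way. In this section $o(1)$ refers to $P \to \infty$.

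\emph{The exceptional prime.} Let $\ell_*>\sqrt{\log P}$ be the prime given by Lemma \ref{pnt}. Note that $\ell_* \nmid B$. For $v \neq v'$ the ratio
\begin{equation}\label{ratio}
\frac{s_v(m)}{s_{v'}(m)}=\frac{b_{v'}(m+v)}{b_v(m+v')}
\end{equation}
determines $m$. Discard from $\cM$ those $m$ with $\ell_* \mid \prod_vs_v(m)$, and also the at most $|V|^2$ values for which two of the $s_v(m)$ are equal. By hypothesis (iii), at least $P^A/2$ elements remain.

Let $Q$ be the product of the primes up to $P^3$ which do not divide $B\ell_*$, and let $\cP$ be the set of those primes dividing $Q$ which are at most $P$. Each $s_v(m)$ is composed of primes from $\cP$.

\emph{The group.} Put $T:=\varphi(B)\lceil P \rceil$. For $g \in (\Z/T\Z)^{\cP}$, with coordinates represented in $\{0,\dots,T-1\}$, write
\[ \hat g:=\prod_{\ell \in \cP}\ell^{g_\ell}. \]
Then $\log\hat g \ll P^{5/2}$. The map $g \mapsto \hat g \md B$ is a homomorphism to $(\Z/B\Z)^\times$, and we let $G$ be its kernel.

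Let $a_v(m)$ be minus the vector of exponents of $s_v(m)$. It lies in $G$ because $s_v(m) \equiv 1 \md B$. The exponents have sum at most $2\sqrt P<T/2$, so $a_v(m)-a_{v'}(m)$ determines the ratio \eqref{ratio}. This proves (a) of Definition \ref{system-def}.

If $s_v(m) \mid \hat g$, then
\begin{equation}\label{no-wrap}
\widehat{g+a_v(m)}=\hat g/s_v(m).
\end{equation}
Since $G$ contains $\varphi(B)(\Z/T\Z)^{\cP}$, each coordinate of a uniform $g \in G$ is uniform on a subgroup of order at least $P$. Hence for all $v$ and $m$,
\begin{equation}\label{wrap}
\PP_{g \in G}\big(s_v(m) \nmid \hat g\big) \leq 2P^{-1/2}.
\end{equation}

\emph{The functions.} Choose $0 \leq t_0<B$ with $Qt_0 \equiv y_0 \md B$. Let $U:=[X]$, and define linear forms
\[ L_{v,g}(u):=Q\hat g\,(Bu+t_0)+b_v. \]
The constant term is congruent to $b_v$ modulo $Q$, and to $y_0+b_v$ modulo $B$. It is therefore coprime to $QB$ and congruent to $1 \md q$. So these forms are standard in the sense of Appendix \ref{sieve-app}, where $\varrho=\varphi(QB)/QB$. Put
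\[ f_v(u,g):=C_1\varrho\log X \cdot 1_{\cE_r(X)}\big(L_{v,g}(u)\big), \qquad \nu_v^K(u,g):=\tfrac12+\tfrac12\nu_K\big(L_{v,g}(u)\big), \]
where $\nu_K$ is the sieve weight \eqref{weight}. By Lemma \ref{supply}, (b) holds for a suitable $C_1=C_1(q,r)$.

On $\cE_r(X)$ the divisor sum in \eqref{weight} equals $1$. Hence $f_v \leq \kappa(K)\nu_v^K$, where $\kappa(K)=C_2K$ and $C_2=C_2(q,r)$. We now let $J$ be the constant of Theorem \ref{transfer} for $k$ and this $\kappa$, and put
\[ A:=10(4^J+J)+1. \]
Both depend only on $k$, $q$ and $r$.

The resultant of $L_{v,g}$ and $L_{v',g'}$ is $QB(\hat gb_{v'}-\hat g'b_v)$. If $g \neq g'$ this is non-zero, because the primes of $\cP$ do not divide $b_vb_{v'}$, and it has $O(P^{5/2})$ prime factors exceeding $P^3$. By Lemma \ref{linear-forms}, the averages in (c) are $1+o(1)$ when the $g_i$ are distinct, and are always $O(P^{A-1})$. So (c) holds for large $P$, and we have a $(\kappa,J)$-system.

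\emph{Conclusion.} Theorem \ref{transfer} gives $x$ and $j$ for which \eqref{count} holds. For fixed $g$ and $m$ the elements $g+a_v(m)$ are distinct. So by Lemma \ref{linear-forms} with $K=k$, the average over $u$ in \eqref{count} is $O(1)$. By \eqref{wrap}, the pairs $(g,m)$ for which some $s_v(m)$ fails to divide $\hat g$ therefore contribute $o(1)$.

We may thus fix a pair $(g,m)$ which satisfies \eqref{no-wrap} for all $v$, and for which the average over $u$ is at least $1/2J$. As $f_v \ll \log X$, there are $\gg X/\log^kX$ values of $u$ for which the product in \eqref{count} is non-zero. For each of them put
\[ n:=Q\hat g\,(Bu+t_0)+m+x. \]
These are distinct elements of $[Xe^{P^4}]$. If $h \in H$ and $v=x+jh$, then
\[ n+jh=Q\hat g\,(Bu+t_0)+b_vs_v(m)=s_v(m)\,L_{v,\,g+a_v(m)}(u). \]
The last factor lies in $\cE_r(X)$ and is congruent to $b_v$ modulo every prime in $\cP$. This proves Proposition \ref{lift}, and with it the Main Theorem. \qed

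\appendix

\section{Some tools from ergodic theory}\label{ergodic-app}

We use the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl} in the following form. Let $\mathbf e_1,\dots,\mathbf e_k$ be the basis vectors of $\Z^k$.

\begin{lemma}[Uniform recurrence along squares]\label{recurrence}
For $k \geq 1$ and $\delta>0$ there are $C_0 \in \N$ and $c_0>0$ with the following property. If $A_n$ \textup{(}$n \in [C_0]^k$\textup{)} are events of probability at least $\delta$, then for some $n \in [C_0]^k$ and $c \in [C_0]$ all the points $n+c^2\mathbf e_i$ lie in $[C_0]^k$, and
\[ \PP\Big(\bigcap_{i=1}^kA_{n+c^2\mathbf e_i}\Big) \geq c_0. \]
\end{lemma}

\begin{proof}
By \cite{bl} we may choose $C_0$ so that every subset of $[C_0]^k$ of density at least $\delta/2$ contains a configuration $n,n+c^2\mathbf e_1,\dots,n+c^2\mathbf e_k$ with $c \geq 1$. With probability at least $\delta/2$, the set of $n$ for which $A_n$ occurs has density at least $\delta/2$. Now apply the pigeonhole principle to $(n,c)$.
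\end{proof}

Let $T_1,\dots,T_d$ be commuting invertible measure-preserving transformations of a standard probability space $(\Omega,\sigma)$. All functions are real, and $TF$ means $F \circ T$. The following facts are proved in \cite[\S\S 2 and 4]{host}.

\begin{theorem}[Host]\label{host-thm}
There is a measure $\sigma^*$ on $\Omega^{\{0,1\}^d}$, the \emph{box measure}, all of whose marginals are $\sigma$, with the following properties.
\begin{itemize}
\item[(i)] For bounded $F_\epsilon$, the integral $\int\prod_\epsilon F_\epsilon(\omega_\epsilon)\,d\sigma^*$ equals
\begin{equation}\label{box}
\lim_{N_d \to \infty}\E_{n_d \in [N_d]}\cdots\lim_{N_1 \to \infty}\E_{n_1 \in [N_1]}\int\prod_\epsilon T_1^{\epsilon_1n_1}\cdots T_d^{\epsilon_dn_d}F_\epsilon\,d\sigma.
\end{equation}
\item[(ii)] For each $l$, the faces $\epsilon_l=0$ and $\epsilon_l=1$ have the same law, and $\sigma^*$ is a relatively independent self-joining of it. In particular, for square-integrable $\Pi,\Pi'$ the form
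\[ \langle\Pi,\Pi'\rangle_l:=\int\Pi\big((\omega_\epsilon)_{\epsilon_l=0}\big)\,\Pi'\big((\omega_\epsilon)_{\epsilon_l=1}\big)\,d\sigma^* \]
is symmetric and positive semidefinite.
\item[(iii)] The quantity $\|F\|_{T_1,\dots,T_d}:=(\int\prod_\epsilon F(\omega_\epsilon)\,d\sigma^*)^{1/2^d}$ is a seminorm on $L^\infty(\sigma)$, symmetric in the $T_l$. The magnitude of \eqref{box} is at most the product of the seminorms of the $F_\epsilon$. If $d \geq 2$ then
\begin{equation}\label{recursion}
\|F\|_{T_1,\dots,T_d}^{2^d}=\lim_{N \to \infty}\E_{n \in [N]}\|F \cdot T_d^nF\|_{T_1,\dots,T_{d-1}}^{2^{d-1}}.
\end{equation}
\item[(iv)] Let $\cZ$ be the $\sigma$-algebra of sets $A$ for which $1_A(\omega_0)$ agrees $\sigma^*$-almost everywhere with a function of $(\omega_\epsilon)_{\epsilon \neq 0}$. Then $\|F\|_{T_1,\dots,T_d}=0$ if and only if $\E(F \mid \cZ)=0$.
\item[(v)] If $S_1,\dots,S_t$ are commuting invertible measure-preserving transformations and $|F_i| \leq 1$, then
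\[ \limsup_{N \to \infty}\Big\|\E_{n \in [N]}\prod_{i=1}^tS_i^nF_i\Big\|_{L^2} \leq \|F_1\|_{S_1,\,S_2S_1^{-1},\dots,\,S_tS_1^{-1}}. \]
\end{itemize}
\end{theorem}

By approximation, (i) remains true when $F_0$ is only in $L^2$. By the inequality in (iii), with the function $1$ on one face, adding a transformation to the list cannot decrease the seminorm.

The \emph{box dual} of bounded functions $(F_\epsilon)_{\epsilon \neq 0}$ is the function
\[ \E_{\sigma^*}\Big(\prod_{\epsilon \neq 0}F_\epsilon(\omega_\epsilon) \Bigm| \omega_0\Big) \]
on $\Omega$.

\begin{lemma}\label{box-duals}
Box duals are $\cZ$-measurable. They span a dense subspace of $L^2(\cZ)$, even if the $F_\epsilon$ are restricted to a set of bounded functions whose span is dense in every $L^p$, $p<\infty$.
\end{lemma}

\begin{proof}
By (iii) and (iv), a box dual is orthogonal to every bounded $F$ with $\E(F \mid \cZ)=0$. This gives the first claim. Suppose that $\psi \in L^2(\cZ)$ is orthogonal to all the duals in question. Then $\psi(\omega_0)$ is orthogonal to every square-integrable function of the other coordinates. By the definition of $\cZ$ it is itself such a function, so $\psi=0$.
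\end{proof}

\begin{lemma}[$\cZ$ is characteristic along primes]\label{characteristic}
In the setting of \S \ref{model-sec}, let $F_1,\dots,F_k \in L^\infty(\sigma)$, and suppose that $\E(F_i \mid \cZ)=0$ for some $i$. Then for each $c \geq 1$,
\[ \lim_{N \to \infty}\E_{p \leq N,\ p \equiv 1 \md 4}\int\prod_{l=1}^kS^{c^2pe_l}F_l\,d\sigma=0. \]
\end{lemma}

\begin{proof}
By (iv), the seminorm of $F_i$ for $S^{\gamma_1},\dots,S^{\gamma_d}$ vanishes. The terms in \eqref{recursion} are non-negative, so it still vanishes if one transformation is replaced by its $a$-th power. By symmetry we may replace them all.

Let $\alpha(n):=\int\prod_lS^{c^2ne_l}F_l\,d\sigma$, and restrict $n$ to a progression of difference $a$. Choose $i' \neq i$ and compose the integrand with $S^{-c^2ne_{i'}}$. Then (v) bounds the limiting mean of $\alpha$ along the progression by a multiple of the seminorm of $F_i$ for the transformations $S^{ac^2(e_i-e_{i'})}$ and $S^{ac^2(e_l-e_i)}$, $l \neq i,i'$. This seminorm is zero by monotonicity. So $\alpha$ has mean zero along every progression.

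The same is then true of $\alpha(n)1_{n \equiv 1 \md 4}$. This is again a multiple correlation sequence for commuting transformations, as one sees by taking the product with a rotation on $\Z/4\Z$. For such a sequence $\alpha'$, the comparison principle of Frantzikinakis, Host and Kra \cite[Proposition 3.6]{fhk} implies that
\[ \lim_{w \to \infty}\limsup_{N \to \infty}\big|\E_{p \leq N}\alpha'(p)-\E_{n \leq N,\ (n,w!)=1}\alpha'(n)\big|=0. \]
(It rests on the Gowers uniformity of the primes \cite{gt-linear,gt-mobius,gtz}.) The lemma follows.
\end{proof}

\section{Prime number and sieve estimates}\label{sieve-app}

In this appendix $q,r,K$ are fixed and implied constants may depend on them. We let $P \to \infty$ and put $X=\exp(P^{10})$. We avoid a possible exceptional zero by omitting one prime, as is done for example in \cite{bfm}.

\begin{lemma}\label{pnt}
There is a prime $\ell_*>\sqrt{\log P}$ with the following property. If $\alpha \leq e^{P^4}$, $\ell_* \nmid \alpha$ and $z \geq X^{1/r}$, then each reduced residue class modulo $\alpha$ contains $\gg z/(\varphi(\alpha)\log z)$ primes in $[z/2,z]$.
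\end{lemma}

\begin{proof}
We use \cite[Chapters 14 and 20]{davenport}. For some absolute $c>0$, at most one primitive real character of conductor $q_* \leq e^{P^4}$ has a real zero exceeding $1-cP^{-4}$. If it exists then $q_* \geq P$. Since $q_*/(q_*,8)$ is squarefree, $q_*$ then has a prime factor $\ell_* \gg \log P$. If it does not exist, let $\ell_*$ be any prime exceeding $P^3$. In either case, for $(a,\alpha)=1$ and $y \geq X^{1/r}/2$,
\[ \psi(y;\alpha,a)=\frac{y}{\varphi(\alpha)}\Big(1+O\big(y^{-cP^{-4}}\big)\Big)+O\big(ye^{-c\sqrt{\log y}}\big)=(1+o(1))\frac{y}{\varphi(\alpha)}, \]
and the lemma follows.
\end{proof}

Let $\mathcal Q$ be the set of primes up to $P^3$ other than $\ell_*$, and put $\varrho:=\prod_{\ell \in \mathcal Q}(1-1/\ell)$. Call a form $L(u)=\alpha u+\beta$ \emph{standard} if the set of prime factors of $\alpha$ is $\mathcal Q$, and
\[ q \mid \alpha, \quad 0<\alpha \leq e^{P^4}, \quad 0<\beta \leq 2\alpha, \quad (\alpha,\beta)=1, \quad \beta \equiv 1 \md q. \]

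\begin{lemma}\label{supply}
If $L$ is standard, then $L(u) \in \cE_r(X)$ for $\gg X/(\varrho\log X)$ values of $u \in [X]$.
\end{lemma}

\begin{proof}
Choose primes $p_1,\dots,p_{r-1} \equiv 1 \md q$ in $[X^{1/(r+1)},X^{1/r}]$. The sum of $1/(p_1\cdots p_{r-1})$ over all choices is $\gg 1$. The number $z:=\alpha X/(p_1\cdots p_{r-1})$ lies in $[X^{1/r},X^{2/r}]$. By Lemma \ref{pnt} there are $\gg z/(\varphi(\alpha)\log X)$ primes $p_r \in [z/2,z]$ with $p_1\cdots p_r \equiv \beta \md \alpha$. Each has $p_r \equiv 1 \md q$, and $p_1\cdots p_r=L(u)$ for some $u \in [X]$. Each $u$ arises at most $r!$ times, and $\varphi(\alpha)/\alpha=\varrho$.
\end{proof}

Fix a smooth function $\chi:\R \to [0,1]$, supported on $[-1,1]$, with $\chi(0)=1$. Put $c_\chi:=\int_0^\infty\chi'(y)^2\,dy$ and $R:=X^{1/(4Kr)}$, and define
\begin{equation}\label{weight}
\nu_K(n):=\frac{\varrho\log R}{c_\chi}\Big(\sum_{d \mid n}\mu(d)\chi\Big(\frac{\log d}{\log R}\Big)\Big)^2.
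\end{equation}
The next estimate is proved as in \cite[Appendix D]{gt-linear}. We give the argument because our coefficients are large.

\begin{lemma}[Linear forms estimate]\label{linear-forms}
Let $t \leq K$, and let $L_i(u)=\alpha_iu+\beta_i$ be standard forms for $1 \leq i \leq t$. Then
\[ \E_{u \in [X]}\prod_{i=1}^t\nu_K(L_i(u)) \ll (\log X)^{4^t+t}. \]
If $\Delta:=\prod_{i<i'}(\alpha_i\beta_{i'}-\alpha_{i'}\beta_i)$ is non-zero and has $O(P^{5/2})$ prime factors exceeding $P^3$, then the average is $1+o(1)$, uniformly in the forms.
\end{lemma}

\begin{proof}
Expand the squares into sums over squarefree $d_i,d_i' \leq R$. A prime in $\mathcal Q$ divides no value of any $L_i$, and modulo any other prime each $L_i$ has exactly one root. So the conditions $[d_i,d_i'] \mid L_i(u)$ define either the empty set or one residue class modulo the least common multiple of all the $d_i,d_i'$. Let $\delta(d,d')$ be the density of this set. Up to an error $O(X^{-1/3})$, the average is $(\varrho\log R/c_\chi)^t$ times
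\begin{equation}\label{main-sum}
\sum_{d,d'}\delta(d,d')\prod_{i=1}^t\mu(d_i)\mu(d_i')\chi\Big(\frac{\log d_i}{\log R}\Big)\chi\Big(\frac{\log d_i'}{\log R}\Big).
\end{equation}
This is at most $\prod_{\ell \leq R}(1+4^t/\ell)$ in magnitude, which gives the first claim.

For the second, write $\chi(y)=\int_\R\Psi(\xi)e^{-(1+\mathrm i\xi)y}\,d\xi$ with $\Psi$ rapidly decreasing. Put $z_i:=(1+\mathrm i\xi_i)/\log R$, and define $z_i'$ similarly. Then \eqref{main-sum} is the integral of an Euler product $\prod_{\ell \notin \mathcal Q}E_\ell$ against $\prod_i\Psi(\xi_i)\Psi(\xi_i')$. We have $E_\ell=1+O(\ell^{-1-1/\log R})$, so the product is $O(\log^{O(1)}X)$. We may therefore restrict to $|\xi_i|,|\xi_i'| \leq \sqrt{\log X}$ with negligible error.

If $\ell \nmid \Delta$ then the roots of the $L_i$ modulo $\ell$ are distinct. Hence for all $\ell \notin \mathcal Q$,
\[ E_\ell=\Big(1+O\Big(\frac1{\ell^2}+\frac{1_{\ell \mid \Delta}}{\ell}\Big)\Big)\prod_{i=1}^t\frac{(1-\ell^{-1-z_i})(1-\ell^{-1-z_i'})}{1-\ell^{-1-z_i-z_i'}}. \]
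The error terms have sum $O(1/\ell_*+P^{-1/2})=o(1)$. If $\Re z>0$ and $|z| \ll P^{-5}$, then
\[ \prod_{\ell \notin \mathcal Q}(1-\ell^{-1-z})=\zeta(1+z)^{-1}\prod_{\ell \in \mathcal Q}(1-\ell^{-1-z})^{-1}=(1+o(1))\frac z\varrho. \]
It follows that
\[ \prod_{\ell \notin \mathcal Q}E_\ell=\frac{1+o(1)}{(\varrho\log R)^t}\prod_{i=1}^t\frac{(1+\mathrm i\xi_i)(1+\mathrm i\xi_i')}{2+\mathrm i\xi_i+\mathrm i\xi_i'}. \]
By the decay of $\Psi$ we may integrate this and restore the full range of integration. Finally, differentiating the formula for $\chi$, squaring and integrating over $y>0$ gives
\[ \iint\frac{(1+\mathrm i\xi)(1+\mathrm i\xi')}{2+\mathrm i\xi+\mathrm i\xi'}\Psi(\xi)\Psi(\xi')\,d\xi\,d\xi'=c_\chi. \]
So \eqref{main-sum} equals $(1+o(1))(c_\chi/\varrho\log R)^t$, as required.
\end{proof}

\end{document}
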